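\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\en}{\mathbf{e}}
\newcommand{\ex}[1]{\langle #1\rangle}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks[1]

\begin{document}

\title{Derivation of the Landau--Lifshitz--Maxwell equations from the quantum Heisenberg ferromagnet at fixed spin}
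\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We derive the Landau--Lifshitz equation from the Schr\"odinger dynamics of the nearest-neighbour quantum Heisenberg ferromagnet. The spin may be fixed, for instance equal to $1/2$, and the exchange interaction is not of mean-field type. We allow for anisotropy, a Dzyaloshinskii--Moriya term and a coupling to the quantized electromagnetic field, whose ultraviolet cutoff may reach the edge of the Brillouin zone. The limit is then the Landau--Lifshitz--Maxwell system without cutoff. For smooth solutions we obtain an explicit rate of convergence in the energy norm. The proof carries over to spin systems the functional of Leopold and Pickl \cite{LP}, which combines the counting of excitations with the fluctuations of the field around a coherent state. In addition, for all data of bounded energy and all times, every limit point of the quantum dynamics is a mixture of weak solutions.
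\end{abstract}

\noindent
\textbf{MSC class:} 35Q60, 81V10, 82C10, 82D40

\section{Introduction}

A ferromagnet consists of a huge number of quantum spins, yet it is usually described by a single classical field $m$ of unit vectors. Landau and Lifshitz \cite{LL} proposed that $m$ precesses around an effective magnetic field. Without damping, and with exchange forces only, their equation reads
\begin{align}\label{eq:LL}
\partial_t m=m\times\Delta m .
\end{align}
If the electromagnetic field of the magnet is included, \eqref{eq:LL} is coupled to Maxwell's equations. The microscopic counterpart is a lattice of $N=L^3$ spins of size $S$ together with a photon field,
\begin{align}
\mathcal{H}^{(N)}=(\C^{2S+1})^{\otimes N}\otimes\mathcal{F},
\end{align}
in which neighbouring spins interact through the Heisenberg exchange. One prepares the spins along a slowly varying profile $m_0$ and the photons in a coherent state with fields $(E_0,B_0)$, and asks whether the following diagram commutes:
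\begin{equation}
\begin{CD}
\Psi_{N,0} @>{N\to\infty}>> (m_0,E_0,B_0)\\
@V\text{Schr\"odinger}VV @VV\text{Landau--Lifshitz--Maxwell}V\\
\Psi_{N,t} @>{N\to\infty}>> (m_t,E_t,B_t).
\end{CD}
\end{equation}
Classical spin dynamics has been derived when $S\to\infty$, and when each spin interacts with a macroscopic number of others \cite{MPS,FKL}. In a real magnet the spin is small and the exchange has short range. It is expected that \eqref{eq:LL} holds at long wavelengths also in this case, see for example \cite{Kru}. To our knowledge this has not been proved, with or without photons. The difficulty is that the field which a spin feels from its neighbours has quantum fluctuations of order one, and that these act over microscopic times of order $L^2$.

We settle this problem here. Our starting point is the work of Leopold and Pickl \cite{LP} on the Nelson model. They add up the fraction of particles outside a condensate, the fluctuations of the field around a classical mode function and the kinetic energy of the excited particles, and prove a Gr\"onwall estimate for the sum. We use a sum of the same kind, with flipped spins in place of excited particles. Its growth rate turns out to be independent of $L$ and of the cutoff. The reason is that all large terms in its time derivative change sign when two neighbouring spins are exchanged, and are therefore controlled by the exchange energy.

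\section{Setting of the problem}

Let $L\ge5$ be an integer, $\eps=1/L$ and $N=L^3$. We consider the lattice $\T_\eps=\eps\Z^3/\Z^3$ in the torus $\T=\R^3/\Z^3$ and write
\[
\av_x=N^{-1}\sum_{x\in\T_\eps},\qquad \nabla_jf(x)=\eps^{-1}\big(f(x+\eps e_j)-f(x)\big).
\]
Each site carries a spin $S\in\{\frac12,1,\frac32,\dots\}$. We denote by $s_x=(s_x^1,s_x^2,s_x^3)$ the spin operators divided by $S$, so that $[s_x^1,s_x^2]=iS^{-1}s_x^3$ and cyclically. We set $\hbar=(SN)^{-1}$.

The photons have wave vectors in $\cK=\{k\in2\pi\Z^3:0<|k|\le\Lambda\}$, where
\begin{align}\label{eq:cutoff}
2\pi\le\Lambda<\pi/\eps .
\end{align}
Their Fock space $\mathcal F$ carries vector-valued annihilation operators $a_k$ with $k\cdot a_k=0$ and $[a_k^i,(a_l^j)^*]=\delta_{kl}(\delta_{ij}-k_ik_j/|k|^2)$. The field energy is $H_f=\sum_{k}|k|\,a_k^*\cdot a_k$, and the fields are
\begin{align}\label{eq:fields}
\hat E(x)=\sum_{k\in\cK}\sqrt{\frac{\hbar|k|}{2}}\,\big(ie^{ikx}a_k+\text{h.c.}\big),\qquad
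\hat B(x)=\sum_{k\in\cK}\sqrt{\frac{\hbar}{2|k|}}\,\big(ie^{ikx}k\times a_k+\text{h.c.}\big).
\end{align}
We fix $g\in\R$, real antisymmetric $3\times3$ matrices $D_1,D_2,D_3$ (the Dzyaloshinskii--Moriya interaction) and real symmetric matrices $K_1,K_2,K_3$ (the anisotropy). With $J_j=-\eps^{-2}+\eps^{-1}D_j+K_j$, the Hamiltonian is
\begin{align}\label{eq:H}
H_N=\hbar^{-1}\av_x\Big[\sum_{j=1}^3\big(\eps^{-2}+s_x\cdot J_js_{x+\eps e_j}\big)-g\,s_x\cdot\hat B(x)\Big]+H_f .
\end{align}
It is self-adjoint on $\mathcal D(H_f)$ by the Kato--Rellich theorem. A \emph{state} is a normalized vector in $\mathcal D(H_f^{1/2})$, and $\Psi_{N,t}=e^{-itH_N}\Psi_{N,0}$.

For $g=0$ and $D_j=K_j=0$ the spin part of $H_N$ is $L^2/S$ times the Heisenberg Hamiltonian $\sum_{\langle xy\rangle}(S^2-\vec S_x\cdot\vec S_y)$. In this case nothing is rescaled except space and time. The remaining terms are scaled so that they all contribute to the limit. In particular each spin couples to the photons with a factor of order $N^{-1/2}$, as the particles do in \cite{LP}.

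The effective equations for $m:[0,T]\times\T\to\mathbb S^2$ and $E,B:[0,T]\times\T\to\R^3$ are
\begin{align}\label{eq:LLM}
\begin{cases}
\partial_tm=m\times(-\cA m+gB),\qquad \cA=-\Delta+2\sum_j(D_j\partial_j+K_j),\\
\partial_tE=\curl(B-gm),\\
\partial_tB=-\curl E,
\end{cases}
\end{align}
where $E$ and $B$ have zero divergence and zero mean. The energy of $u=(m,E,B)$ is
\begin{align}
\cE(u)=\int_\T\Big[\tfrac12|\nabla m|^2+\sum_jm\cdot(D_j\partial_j+K_j)m-g\,m\cdot B+\tfrac12|E|^2+\tfrac12|B|^2\Big].
\end{align}
A \emph{mode function} is a family $\alpha=(\alpha_k)_{k\in\cK}$ in $\C^3$ with $k\cdot\alpha_k=0$. Replacing $\hbar^{1/2}a_k$ by $\alpha_k$ in \eqref{eq:fields} gives classical fields $E_\alpha,B_\alpha$. For a solution of \eqref{eq:LLM} we let $\alpha_t$ be the unique mode function for which these are the Fourier series of $E_t,B_t$ truncated to $\cK$. The simplest initial states are
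\begin{align}\label{eq:product}
\Psi_{N,0}=\bigotimes_{x\in\T_\eps}|m_0(x)\rangle\otimes\Omega_{\alpha_0}.
\end{align}
Here $|n\rangle$ is the normalized spin state with $(n\cdot s)|n\rangle=|n\rangle$, and $\Omega_\alpha$ is the coherent state with $\hbar^{1/2}a_k\Omega_\alpha=\alpha_k\Omega_\alpha$.

\section{Main result}

Let $m_{N,t}(x)$, $E_{N,t}(x)$ and $B_{N,t}(x)$ be the expectations of $s_x$, $\hat E(x)$ and $\hat B(x)$ in $\Psi_{N,t}$. For $A\subset\T_\eps$ let $\gamma^A_{N,t}$ be the reduced density matrix of the spins in $A$, and let $P^A_{m}$ be the projection onto $\bigotimes_{x\in A}|m(x)\rangle$.

A \emph{test function} is a triple $\xi=(f,f_E,f_B)$ of $\R^3$-valued trigonometric polynomials. It defines a quantum and a classical observable,
\[
X(\xi)=\av_x\big(s_x\cdot f+\hat E\cdot f_E+\hat B\cdot f_B\big),\qquad
\ell_\xi(u)=\int_\T\big(m\cdot f+E\cdot f_E+B\cdot f_B\big).
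\]

\begin{definition}
A \emph{smooth solution} is a solution of \eqref{eq:LLM} of class $C^\infty([0,T]\times\T)$.

Let $\cX$ be the set of $u=(m,E,B)\in H^1\times L^2\times L^2$ such that $|m|=1$ and $E,B$ have zero divergence and zero mean. Put $\mathfrak e(u)=1+\frac12(\|\nabla m\|_2^2+\|E\|_2^2+\|B\|_2^2)$. A curve of distributions $(u_t)_{0\le t\le T}$ is a \emph{weak solution} if $u_t\in\cX$ for almost every $t$, $\int_0^T\mathfrak e(u_t)\,dt<\infty$, and each $\ell_\xi(u_t)$ is absolutely continuous with derivative $V_\xi(u_t)$, where
\begin{align}\label{eq:V}
V_\xi(u)=\int_\T\Big[&-\sum_j\partial_jf\cdot(m\times\partial_jm)+f\cdot\Big(m\times\big(gB-2\sum_j(D_j\partial_j+K_j)m\big)\Big)\nonumber\\
&+(B-gm)\cdot\curl f_E-E\cdot\curl f_B\Big].
\end{align}
\end{definition}

Given $m:\T\to\mathbb S^2$, let $R_{x,j}$ be a rotation by the smallest angle which maps $m(x)$ to $m(x+\eps e_j)$. With these rotations taken for $m_0$, we measure the distance of $\Psi_{N,0}$ from \eqref{eq:product} by
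\begin{align}
a_N&=\tfrac12\av_x\big(1-m_{N,0}(x)\cdot m_0(x)\big),\qquad
b_N=\sum_{k\in\cK}|k|\,\|(\hbar^{1/2}a_k-\alpha_{0,k})\Psi_{N,0}\|^2,\nonumber\\
c_N&=\frac{1}{4\eps^2}\sum_j\av_x\big\langle\Psi_{N,0},\big(1-(R_{x,j}s_x)\cdot s_{x+\eps e_j}\big)\Psi_{N,0}\big\rangle .
\end{align}

\begin{theorem}\label{thm:main}
Let $(m,E,B)$ be a smooth solution on $[0,T]$ and let $p>0$. There is a constant $C$, independent of $N$, $S$, $\Lambda$ and the state $\Psi_{N,0}$, with the following property. Set
\begin{align}
r_N=N^{-2/3}+\frac{\Lambda^2}{SN}+\Lambda^{-p},\qquad \delta_N=a_N+b_N+c_N+r_N .
\end{align}
Then, for all $t\in[0,T]$ and $A\subset\T_\eps$,
\begin{align}
\av_x\Big(|m_{N,t}-m_t|^2+\sum_j|\nabla_j(m_{N,t}-m_t)|^2\Big)&\le C\delta_N,\label{eq:main1}\\
\av_x\Big(\Tr\big|\gamma^{x+A}_{N,t}-P^{x+A}_{m_t}\big|\Big)^2&\le CS|A|\,\delta_N,\label{eq:main2}\\
\|E_{N,t}-E_t\|_2^2+\|B_{N,t}-B_t\|_2^2+\sum_{k\in\cK}|k|\,\|(\hbar^{1/2}a_k-\alpha_{t,k})\Psi_{N,t}\|^2&\le C\delta_N.\label{eq:main3}
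\end{align}
For the product state \eqref{eq:product} one has $\delta_N=r_N$.
\end{theorem}

By \eqref{eq:cutoff}, $\Lambda^2/(SN)\le2\pi^2N^{-1/3}$. Hence $r_N\to0$ whenever $N,\Lambda\to\infty$. The condition $a_N+b_N+c_N\to0$ needs no product structure. It follows from weak convergence of the initial expectations and convergence of the energy (Lemma~\ref{lem:initial}).

\begin{remark}\label{rem:dim}
Without photons the model makes sense in every dimension $d$. Then \eqref{eq:main1} and \eqref{eq:main2} hold with $r_N=\eps$ for $d=1$, $r_N=\eps^2|\log\eps|$ for $d=2$ and $r_N=\eps^2$ for $d\ge3$. This includes the spin $1/2$ Heisenberg chain.
\end{remark}

Theorem~\ref{thm:main} takes the smooth solution as given. For \eqref{eq:LL}, smooth data have a smooth solution for some positive time \cite{DW}. Our second theorem assumes nothing about the effective equations and holds for all times.

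\begin{theorem}\label{thm:weak}
Let $N,\Lambda\to\infty$ subject to \eqref{eq:cutoff}, with arbitrary $S=S_N$. Let $\Psi_{N,0}$ be states with $\sup_N\hbar\ex{\Psi_{N,0},H_N\Psi_{N,0}}<\infty$, and let $T>0$. Then there are a subsequence and a probability measure $\mathbb P$ on the weak solutions on $[0,T]$ such that, for all $t\in[0,T]$ and all test functions $\xi$,
\begin{align}
\ex{\Psi_{N,t},e^{iX(\xi)}\Psi_{N,t}}\to\int e^{i\ell_\xi(u_t)}\,d\mathbb P,\qquad
\int\cE(u_t)\,d\mathbb P\le\liminf\hbar\ex{\Psi_{N,0},H_N\Psi_{N,0}} .
\end{align}
\end{theorem}

\begin{remark}
Both theorems concern states whose exchange energy per bond is $O(L^{-2})$ in lattice units, that is, magnets at zero temperature. Accordingly \eqref{eq:LLM} has no damping term. We do not claim that $\mathbb P$ is unique.
\end{remark}

\section{Comparison with the literature}

Sulem, Sulem and Bardos \cite{SSB} obtained \eqref{eq:LL} as the continuum limit of a lattice of classical spins. For quantum spins the closest result known to us is that of Fr\"ohlich, Knowles and Lenzmann \cite{FKL}. They treat the limit $S\to\infty$ at fixed lattice spacing, and a continuum limit in which the exchange has macroscopic range, so that an integral operator stands in place of the Laplacian. A limit of mean-field type was considered earlier by Moser, Prets and Spitzer \cite{MPS}. Our theorems require neither large spin nor long range. For the spin $1/2$ chain, Kruczenski \cite{Kru} arrived at \eqref{eq:LL} by a formal path integral argument. Correggi, Giuliani and Seiringer \cite{CGS} justified linear spin wave theory at fixed spin for the free energy, and the first inequality of Lemma~\ref{lem:three} is a form of one used there. A fixed number of spins in a quantized field with fixed cutoff was studied semiclassically in \cite{AJN}.

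The functional below is modelled on \cite{LP}, which extends the counting method of \cite{Pi1} and was applied to the Pauli--Fierz Hamiltonian in \cite{LP2}. In those works the Gr\"onwall constant grows with the cutoff. Energy conservation was used to control the excited particles in \cite{Pi2}, and a similar principle underlies the relative entropy method \cite{Yau}. On the classical side, the cancellations in Lemma~\ref{lem:derivative} are those behind weak--strong uniqueness for the Maxwell--Landau--Lifshitz system \cite{DS}. Lemma~\ref{lem:flow} is a variant of the flow lemma of Jara and Menezes \cite{JM}. The proof of Theorem~\ref{thm:weak} follows the Wigner measure scheme of Ammari and Nier \cite{AN} and uses the superposition principle of \cite{AT}. Its new ingredient is the treatment of the spin current in Lemmas~\ref{lem:three} and \ref{lem:replace}.

\section{Notations}\label{sec:notations}

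We write $\ex O=\ex{\Psi,O\Psi}$ when the state is clear. For vector fields on $\T_\eps$, possibly operator-valued, we put $(f,f')=\av_xf_x\cdot f'_x$. In expressions that refer to a bond we abbreviate $y=x+\eps e_j$ and $R=R_{x,j}$. The symbol of $\nabla_j$ is $d_j(k)=(e^{i\eps k_j}-1)/\eps$, and $\lambda(k)=\sum_j|d_j(k)|^2\ge4|k|^2/\pi^2$ if $\max_j|k_j|\le\pi/\eps$. The operators
\[
(\cL f)_x=\sum_j\big(J_jf_{x+\eps e_j}+J_j^Tf_{x-\eps e_j}\big),\qquad \cA_\eps=\cL+6\eps^{-2}
\]
are symmetric. The second is a finite difference approximation of $\cA$ of order two, and
\begin{align}\label{eq:Hshort}
\hbar H_N=3\eps^{-2}+\tfrac12(s,\cL s)-g(s,\hat B)+\hbar H_f .
\end{align}
By \eqref{eq:cutoff} the functions $e^{ikx}$, $k\in\cK$, are orthonormal on $\T_\eps$. We let $\curl_\Lambda$ be the symmetric Fourier multiplier on $\T_\eps$ which acts as $ik\times$ for $k\in\cK$ and as zero otherwise. Given $m$ and $\alpha$, we set
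\[
\delta s=s-m,\qquad \delta E=\hat E-E_\alpha,\qquad \delta B=\hat B-B_\alpha .
\]

All estimates will be reduced to spin $1/2$. We identify $\C^{2S+1}$ with the symmetric subspace of $(\C^2)^{\otimes2S}$. Then $s_x$ is the mean of $2S$ triples of Pauli matrices. We call the first triple $\sigma_x$ and put $w_x=\sigma_x-m(x)$. By symmetry, \emph{an expectation is unchanged when $s$ is replaced by $\sigma$, provided that no site occurs twice in a product}. We use this without further comment.

\section{The strategy}

In this section and the next, and in Subsections~\ref{sec:prelim} and \ref{sec:exchange}, $\Psi$ is any state, $\alpha$ is any mode function and $m:\T\to\mathbb S^2$ is any Lipschitz map. Constants depend only on $g$, $D_j$, $K_j$ and the Lipschitz constant of $m$. Note that $\|R-1\|=|m(y)-m(x)|\le C\eps$.

The first part of the functional counts flipped spins, and the second is the energy of the photons outside the coherent state.

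\begin{definition}
Let $q_x=\frac12(1-\sigma_x\cdot m(x))$ and $p_x=1-q_x$. We define
\begin{align}
\beta^a=\av_x\ex{q_x},\qquad \beta^b=\sum_{k\in\cK}|k|\,\|(\hbar^{1/2}a_k-\alpha_k)\Psi\|^2 .
\end{align}
\end{definition}

The triple $R\sigma_x$ is unitarily equivalent to $\sigma_x$. Hence $\tau_{x,j}=\frac12(1+(R\sigma_x)\cdot\sigma_y)$ is the unitary involution which exchanges $R\sigma_x$ and $\sigma_y$. Since $Rm(x)=m(y)$, it also exchanges $Rw_x$ and $w_y$. It is the identity on the ranges of $p_xp_y$ and $q_xq_y$, where $R\sigma_x$ and $\sigma_y$ are both parallel or both antiparallel to $m(y)$.

\begin{definition}
With the projections $\Pi_{x,j}=\frac12(1-\tau_{x,j})$ we define
\begin{align}
\beta^c=\eps^{-2}\sum_j\av_x\|\Pi_{x,j}\Psi\|^2,\qquad \beta=\beta^a+\beta^b+\beta^c .
\end{align}
\end{definition}

Thus $\beta^c$ is the exchange energy in a frame that turns with $m$. It takes over the role of the kinetic energy of the excited particles in \cite{LP}. We use it as follows. Call a symmetric operator $O$ \emph{odd} under a unitary involution $\tau=1-2\Pi$ if $\tau O\tau=-O$. Then $O=\Pi O+O\Pi$, and so
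\begin{align}\label{eq:odd}
|\ex O|\le2\|\Pi\Psi\|\,\|O\Psi\| .
\end{align}
Instead of $\beta^b$ and $\beta^c$ we will differentiate the conserved energy minus its linearization at $(m,\alpha)$.

\begin{definition}
Let $h=-\cA_\eps m+gB_\alpha$ and $\cE_\eps=\frac12(m,\cA_\eps m)-g(m,B_\alpha)+\frac12(E_\alpha,E_\alpha)+\frac12(B_\alpha,B_\alpha)$. The \emph{relative energy} is
\begin{align}\label{eq:R}
\cR=\hbar\ex{H_N}-\cE_\eps+\big\langle(\delta s,h)-(\delta E,E_\alpha)-(\delta B,B_\alpha-gm)\big\rangle .
\end{align}
\end{definition}

The proof of Theorem~\ref{thm:main} has three steps.
\begin{enumerate}
\item The functional $\beta$ controls the quantities in the theorem (Lemma~\ref{lem:rdm}).
\item Along the two evolutions, $|d_t\beta^a|+|d_t\cR|\le C(\beta+r_N)$ (Lemma~\ref{lem:growth}).
\item For large $C_1$, $\cR+C_1(\beta^a+r_N)$ is comparable to $\beta+r_N$ (Lemma~\ref{lem:coercive}), so that Gr\"onwall's lemma applies.
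\end{enumerate}

\section{Relation to reduced density matrices}

\begin{lemma}\label{lem:rdm}
Let $\gamma^A$ denote the reduced density matrices of $\Psi$. Then
\begin{gather*}
\av_x|\ex{w_x}|^2\le4\beta^a,\qquad \av_x|\nabla_j\ex{w_x}|^2\le C(\beta^a+\beta^c),\qquad \|\ex{\delta E}\|_2^2+\|\ex{\delta B}\|_2^2\le2\beta^b,\\
\av_x\big(\Tr|\gamma^{x+A}-P_m^{x+A}|\big)^2\le8S|A|\,\beta^a .
\end{gather*}
\end{lemma}

\begin{proof}
Since $|\ex{\sigma_x}|\le1$, we have $|\ex{w_x}|^2\le2-2\ex{\sigma_x}\cdot m(x)=4\ex{q_x}$. Next,
\begin{align}\label{eq:gradient}
\eps\nabla_jw_x=(w_y-Rw_x)+(R-1)w_x .
\end{align}
The first term is odd under $\tau_{x,j}$, so \eqref{eq:odd} gives the second bound. By Parseval's identity the left side of the third bound equals $2\sum_k|k|\,|\ex{\hbar^{1/2}a_k-\alpha_k}|^2$. Finally, $(\Tr|\gamma-P|)^2\le4(1-\Tr\gamma P)$ for a density matrix $\gamma$ and a rank one projection $P$, and $1-P_m^A\le\sum_{x\in A}S(1-s_x\cdot m(x))$.
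\end{proof}

\section{Estimates on the time derivative}

\subsection{Preliminary estimates}\label{sec:prelim}

The fluctuation $\|w_x\Psi\|$ of a single spin is of order one even in a product state. The next lemma shows how to gain smallness nevertheless. For a family $Y=(Y_x)_{x\in\T_\eps}$ of symmetric operators we put $\|Y\|_\Psi^2=\av_x\|Y_x\Psi\|^2$. All families below are affine in the spins and fields. For $\psi:\T_\eps\to\R$ we put $\|\psi\|_*=\max_k|\sum_z\psi(z)e^{-ikz}|$, the norm of convolution with $\psi$ on $\ell^2(\T_\eps)$.

\begin{lemma}\label{lem:basic}
Let $a\in\{1,2,3\}$.
\begin{itemize}
\item[(i)] If $Y_x$ commutes with $\sigma_x$ for all $x$, then $|\av_x\ex{w_x^aY_x}|\le4\sqrt{\beta^a}\,\|Y\|_\Psi$.
\item[(ii)] If $Y_x$ commutes with $\sigma_x$ and $\sigma_{x+\eps e_j}$ for all $x$, then $|\av_x\ex{(\nabla_jw^a_x)Y_x}|\le C\sqrt{\beta^a+\beta^c}\,\|Y\|_\Psi$.
\item[(iii)] If $Y_z=\sum_x\psi(z-x)c_xw_x^a$ with $c_x\in[-1,1]$, then $\|Y\|_\Psi^2\le16\|\psi\|_*^2\,\beta^a+8\sum_z\psi(z)^2$.
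\end{itemize}
\end{lemma}

\begin{proof}
We have $p_xw_x^ap_x=0$. Hence $w_x^a=v_x+v_x^*$ with $v_x=(p_x+\frac12q_x)w_x^aq_x$, where $\|v_x\|\le2$ and $\|v_x\Psi\|\le2\|q_x\Psi\|$. Now (i) follows from $\ex{w_x^aY_x}=2\,\mathrm{Re}\ex{Y_x\Psi,v_x\Psi}$.

For (ii) we insert \eqref{eq:gradient}. The operator $(w_y-Rw_x)^aY_x$ is odd under $\tau_{x,j}$, so its expectation is at most $C\|\Pi_{x,j}\Psi\|\,\|Y_x\Psi\|$ in modulus. The term with $R-1=O(\eps)$ is covered by (i).

For (iii) let $Z_z=\sum_x\psi(z-x)c_xv_x$. Operators at different sites commute, so $[Z_z,Z_z^*]\le4\sum\psi^2$ and
\[
\|Y_z\Psi\|^2\le2\|Z_z\Psi\|^2+2\|Z_z^*\Psi\|^2\le4\|Z_z\Psi\|^2+8\textstyle\sum\psi^2 .
\]
By Parseval's identity, $\av_z\|Z_z\Psi\|^2\le\|\psi\|_*^2\av_x\|v_x\Psi\|^2\le4\|\psi\|_*^2\beta^a$.
\end{proof}

To apply this to two neighbouring spins, we spread one of them over the lattice without letting it meet the other.

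\begin{lemma}\label{lem:flow}
For $i\in\{1,2,3\}$ there are real functions $\psi_0,\dots,\psi_3$ on $\T_\eps$ with $\|\psi_j\|_*\le C$ and $\sum_z\psi_j(z)^2\le C\eps^2$, such that every $f:\T_\eps\to\R$ satisfies
\begin{align}\label{eq:flow}
f(\eps e_i)=\sum_z\psi_0(z)f(z)+\sum_{j=1}^3\sum_z\psi_j(z)\nabla_jf(z).
\end{align}
Moreover $\psi_0(0)=0$, and $\psi_j(0)=\psi_j(-\eps e_j)=0$ for $j\ge1$.
\end{lemma}

\begin{proof}
Let $G$ solve $(1+\sum_j\nabla_j^*\nabla_j)G=\mathbf 1_{\{\eps e_i\}}$. Then \eqref{eq:flow} holds with $G$ and $\nabla_jG$ in place of $\psi_0$ and $\psi_j$. Their Fourier transforms are bounded by $(1+\lambda(k))^{-1/2}\le1$, so their squared $\ell^2$ norms are at most
\begin{align}\label{eq:green}
N^{-1}\sum_k(1+\lambda(k))^{-1}\le C\eps^2,
\end{align}
where $k$ runs through the Brillouin zone. In particular all their values are $O(\eps)$.

We apply this version of \eqref{eq:flow} to the function which equals $f$ away from the origin and $f(\eps e_i)$ at the origin. This moves the weight $G(0)$ to the site $\eps e_i$. Each of the six gradients at the origin becomes $\pm\eps^{-1}(f(z)-f(\eps e_i))$ for a neighbour $z$ of $0$. We write it as a sum of at most four gradients of $f$ along a path from $\eps e_i$ to $z$ that avoids $0$. The resulting coefficients have the required zeros. They differ from the old ones by $O(\eps)$ at a bounded number of sites, so the bounds persist.
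\end{proof}

The central estimate is the following. It allows the antisymmetric part of the coefficient to be of order $\eps^{-1}$.

\begin{lemma}\label{lem:bond}
Let $M_x$ be real $3\times3$ matrices with $\eps\|M_x\|+\|M_x+M_x^T\|\le1$. Then, for $i\in\{1,2,3\}$,
\begin{align}
|\av_x\ex{w_x\cdot M_xw_{x+\eps e_i}}|\le C\sqrt{(\beta^a+\beta^c)(\beta^a+\eps^2)} .
\end{align}
\end{lemma}

\begin{proof}
We first treat arbitrary matrices with $\|M_x\|\le1$. Fix $a,b$ and apply \eqref{eq:flow} to $f(z)=\ex{w_x^aw_{x+z}^b}$, $z\ne0$. The value $f(0)$ does not enter. Multiplying by $M_x^{ab}$ and averaging, we get
\[
\av_xM_x^{ab}\ex{w_x^aw_{x+\eps e_i}^b}=\av_z\ex{w_z^bY_z^0}+\sum_{j=1}^3\av_z\ex{(\nabla_jw_z^b)Y_z^j},\qquad Y_z^j=\sum_x\psi_j(z-x)M_x^{ab}w_x^a .
\]
The zeros of the $\psi_j$ give the commutation properties required in Lemma~\ref{lem:basic}(i) and (ii), and (iii) gives $\|Y^j\|_\Psi^2\le C(\beta^a+\eps^2)$. This proves the bound for bounded matrices.

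It remains to consider $M_x=\eps^{-1}G_x$ with $G_x$ antisymmetric and $\|G_x\|\le1$. With $y=x+\eps e_i$ and $R=R_{x,i}$ we write
\[
w_x\cdot G_xw_y=O_x+w_x\cdot(1-R^T)G_xw_y,\qquad O_x=(Rw_x)\cdot G_xw_y .
\]
The matrix $\eps^{-1}(1-R^T)G_x$ is bounded and falls under the first case. The operator $O_x$ is odd under $\tau_{x,i}$, because $G_x$ is antisymmetric. From $p_xw_xp_x=0$ and $p_yw_yp_y=0$ we get $O_xp_xp_y=q_xq_yO_xp_xp_y$. This vanishes, since $O_x$ is odd and $\tau_{x,i}$ is the identity on the ranges of $p_xp_y$ and $q_xq_y$. Hence $\|O_x\Psi\|\le C(\|q_x\Psi\|+\|q_y\Psi\|)$, and \eqref{eq:odd} yields $\eps^{-1}\av_x|\ex{O_x}|\le C\sqrt{\beta^c\beta^a}$.
\end{proof}

We turn to the photons and split the field into positive and negative frequency parts, as in \cite{LP}. Let $\mu(k)=\overline{\mu(-k)}$, and let $Y$ be the Fourier multiplier $\mu$ applied to one component of $\delta B$. Then $Y=Y^++Y^-$, where $Y^+$ is linear in $\hbar^{1/2}a_k-\alpha_k$ and $Y^-$ is its adjoint. We have $[Y_x^+,Y_x^-]\le\frac\hbar2\sum_k|k||\mu(k)|^2$ and $\av_x\|Y_x^+\Psi\|^2\le\frac12\max|\mu|^2\beta^b$. Therefore
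\begin{align}\label{eq:fieldbound}
\|Y\|_\Psi^2\le2\max_{\cK}|\mu|^2\,\beta^b+\hbar\sum_{k\in\cK}|k|\,|\mu(k)|^2 .
\end{align}
For $\mu=1$ the last term is of order $\hbar\Lambda^4$ and may diverge. We avoid this by moving one derivative to the spins.

\begin{lemma}\label{lem:field}
Let $M_x$ be real $3\times3$ matrices with $\|M_x\|+\max_j\|\nabla_jM_x\|\le1$. Then, for all $\nu\ge1$,
\begin{align}
|\av_x\ex{w_x\cdot M_x\,\delta B(x)}|\le C\nu^{-1}(\beta^b+\beta^c)+C\nu(\beta^a+\hbar\Lambda^2).
\end{align}
\end{lemma}

\begin{proof}
We decompose $\delta B=Y^0+\sum_j\nabla_j^*Y^j$ by means of the multipliers $\mu_0=\nu^2/(\nu^2+\lambda)$ and $\mu_j=d_j/(\nu^2+\lambda)$. They satisfy $|\mu_0|\le\min(1,C\nu/|k|)$ and $|\mu_j|\le\min(1/\nu,C/|k|)$. Since $\sum_{\cK}|k|^{-1}\le C\Lambda^2$, \eqref{eq:fieldbound} gives, for each component,
\[
\|Y^0\|_\Psi^2\le C(\beta^b+\nu^2\hbar\Lambda^2),\qquad \|Y^j\|_\Psi^2\le C(\nu^{-2}\beta^b+\hbar\Lambda^2).
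\]
We sum by parts and use $\nabla_j(M^Tw)_x=M_y^T\nabla_jw_x+(\nabla_jM_x^T)w_x$. The fields commute with all spins. By Lemma~\ref{lem:basic}(i) and (ii), the left side of the claim is at most
\[
C\sqrt{\beta^a}\sqrt{\beta^b+\nu^2\hbar\Lambda^2}+C\sqrt{\beta^a+\beta^c}\sqrt{\nu^{-2}\beta^b+\hbar\Lambda^2}.
\]
Young's inequality finishes the proof.
\end{proof}

\subsection{Estimate on the time derivative of $\beta^a$ and $\cR$}

Now let $\Psi=\Psi_{N,t}$, $m=m_t$ and $\alpha=\alpha_t$ for a smooth solution. On the lattice we have
\begin{align}\label{eq:residual}
\dot m=m\times h+\rho_1,\qquad \dot E_\alpha=\curl_\Lambda(B_\alpha-gm)+\rho_2,\qquad \dot B_\alpha=-\curl_\Lambda E_\alpha,
\end{align}
which defines the residuals $\rho_1$ and $\rho_2$. Explicitly,
\[
\rho_1=m\times\big((\cA_\eps-\cA)m+g(B-B_\alpha)\big).
\]
This is a smooth function on $\T$. By Taylor's formula and the decay of the Fourier coefficients of $B$, its $C^2$ norm is $O(\eps^2+\Lambda^{-p})$. The residual $\rho_2$ arises because the $k$-th Fourier coefficient of $m$ on $\T_\eps$ is the sum of the coefficients on $\T$ at $k+2\pi n/\eps$, $n\in\Z^3$. For $k\in\cK$ the terms with $n\ne0$ have frequency at least $\pi/\eps$, so $\rho_2$ is smaller than any power of $\eps$. Thus, uniformly on $[0,T]\times\T_\eps$,
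\begin{align}\label{eq:consistency}
|\rho_1|+|\cA_\eps\rho_1|+|\rho_2|\le C(\eps^2+\Lambda^{-p}),\qquad |h|+|\nabla_jh|\le C .
\end{align}

\begin{lemma}\label{lem:derivative}
Let $\delta h=-\cL\,\delta s+g\,\delta B$ and $\zeta=-\cA_\eps\delta s+g\,\delta B$. Then
\begin{align}
d_t\beta^a&=-\tfrac12\big\langle(\delta s\times\delta h,m)+(\delta s,\rho_1)\big\rangle,\label{eq:dbeta}\\
d_t\cR&=\big\langle(\delta s\times\delta h,h)+(\zeta,\rho_1)-(\delta E,\rho_2)\big\rangle.\label{eq:dR}
\end{align}
\end{lemma}

\begin{proof}
The commutation relations and \eqref{eq:Hshort} give
\begin{align}\label{eq:heisenberg}
i[H_N,s]=s\times(-\cL s+g\hat B),\quad i[H_N,\hat E]=\curl_\Lambda(\hat B-gs),\quad i[H_N,\hat B]=-\curl_\Lambda\hat E .
\end{align}
There is no ordering problem, because $(\cL s)_x$ does not contain $s_x$. The corresponding equations for expectations hold if $\Psi_{N,0}\in\mathcal D(H_f)$. In integrated form they extend to all states by continuity. All identities below are meant in expectation.

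We have $-\cL s+g\hat B=h+6\eps^{-2}m+\delta h$ and $\zeta=\delta h-6\eps^{-2}\delta s$. Subtracting \eqref{eq:residual} from \eqref{eq:heisenberg} yields
\begin{gather*}
d_t\delta s=\delta s\times h+m\times\zeta+\delta s\times\delta h-\rho_1,\\
d_t\delta E=\curl_\Lambda(\delta B-g\,\delta s)-\rho_2,\qquad d_t\delta B=-\curl_\Lambda\delta E .
\end{gather*}
Since $\beta^a=-\frac12(\delta s,m)$, $\rho_1\cdot m=0$ and $(\delta s\times h,m)=-(\delta s,m\times h)$, we obtain \eqref{eq:dbeta}.

Next we use $(m\times\zeta,h)=-(\zeta,\dot m-\rho_1)$, $\dot h=-\cA_\eps\dot m+g\dot B_\alpha$, and the symmetry of $\cA_\eps$ and $\curl_\Lambda$. With $I=g(\delta s,\dot B_\alpha)-g(\delta B,\dot m)$ we find
\begin{align*}
d_t(\delta s,h)&=I+(\delta s\times\delta h,h)+(\zeta,\rho_1)-(h,\rho_1),\\
d_t\big[(\delta E,E_\alpha)+(\delta B,B_\alpha-gm)\big]&=I+(\delta E,\rho_2)-(E_\alpha,\rho_2),\\
d_t\cE_\eps&=-(h,\rho_1)+(E_\alpha,\rho_2).
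\end{align*}
As $\ex{H_N}$ is conserved, $d_t\cR$ is the first line minus the other two. This is \eqref{eq:dR}.
\end{proof}

\begin{lemma}\label{lem:growth}
On $[0,T]$ we have $|d_t\beta^a|+|d_t\cR|\le C(\beta+r_N)$.
\end{lemma}

\begin{proof}
In the terms that contain $\rho_1$ or $\rho_2$ we move $\cA_\eps$ onto $\rho_1$. By Lemma~\ref{lem:rdm} and \eqref{eq:consistency} they are at most $C\sqrt\beta\,(\eps^2+\Lambda^{-p})$.

It remains to bound $\ex{(\delta s\times\delta h,f)}$ for $f=m$ and $f=h$. No site occurs twice here, so $\delta s$ may be replaced by $w$. Let $F_x$ be the antisymmetric matrix with $v\cdot F_xv'=f(x)\cdot(v\times v')$. Both $F$ and $\nabla_jF$ are bounded. The term $(w\times\delta B,f)=\av_xw_x\cdot F_x\delta B(x)$ is estimated by Lemma~\ref{lem:field} with $\nu=1$. In the other term we collect the two contributions of each bond:
\begin{align}\label{eq:bondsum}
(w\times\cL w,f)=\sum_j\av_x\,w_x\cdot(F_xJ_j-J_jF_y)w_y .
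\end{align}
Here
\[
F_xJ_j-J_jF_y=\eps^{-1}\big(\nabla_jF_x+[F_x,D_j]\big)-D_j\nabla_jF_x+F_xK_j-K_jF_y .
\]
The coefficient of $\eps^{-1}$ is bounded and antisymmetric, and the rest is bounded. Hence Lemma~\ref{lem:bond} applies. Since $\eps^2=N^{-2/3}$, the claim follows.
\end{proof}

\subsection{Control of the exchange energy}\label{sec:exchange}

\begin{lemma}\label{lem:coercive}
For every state, mode function and Lipschitz map $m$,
\begin{align}
|\cR-4\beta^c-\beta^b|\le\tfrac12(\beta^b+\beta^c)+C(\beta^a+\eps^2+\hbar\Lambda^2).
\end{align}
\end{lemma}

\begin{proof}
We expand \eqref{eq:Hshort} around $(m,\alpha)$. For the field energy,
\[
\hbar\ex{H_f}=\tfrac12(E_\alpha,E_\alpha)+\tfrac12(B_\alpha,B_\alpha)+\ex{(\delta E,E_\alpha)+(\delta B,B_\alpha)}+\beta^b .
\]
For the spins we use $\ex{(\delta s,\cL m)}=\ex{(\delta s,\cA_\eps m)}+12\eps^{-2}\beta^a$. Then \eqref{eq:R} becomes
\[
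\cR=12\eps^{-2}\beta^a+\sum_j\av_x\ex{w_x\cdot J_jw_y}-g\ex{(w,\delta B)}+\beta^b .
\]
On the other hand $w_x\cdot m(x)=-2q_x$ and $Rm(x)=m(y)$ give $4\Pi_{x,j}=2q_x+2q_y-w_x\cdot R^Tw_y$. Therefore
\[
\cR-4\beta^c-\beta^b=\sum_j\av_x\big\langle w_x\cdot\big(\eps^{-2}(R^T-1)+\eps^{-1}D_j+K_j\big)w_y\big\rangle-g\ex{(w,\delta B)} .
\]
The matrix in the first term is $O(\eps^{-1})$. Its symmetric part is bounded, because $R+R^T-2=-(R-1)^T(R-1)=O(\eps^2)$. We conclude with Lemma~\ref{lem:bond}, Young's inequality and Lemma~\ref{lem:field} for a large fixed $\nu$.
\end{proof}

\section{Initial states}

By definition, $a_N$, $b_N$ and $c_N$ are the values of $\beta^a$, $\beta^b$ and $\beta^c$ at time zero.

\begin{lemma}\label{lem:initial}
Let $u_0=(m_0,E_0,B_0)\in\cX$ be smooth.
\begin{itemize}
\item[(i)] For the state \eqref{eq:product}, $a_N=b_N=c_N=0$.
\item[(ii)] Let $N,\Lambda\to\infty$. Suppose that $(m_{N,0},f)\to\int m_0\cdot f$ for all smooth $f$, that $(E_{N,0},B_{N,0})\to(E_0,B_0)$ weakly in $L^2$, and that $\limsup\hbar\ex{\Psi_{N,0},H_N\Psi_{N,0}}\le\cE(u_0)$. Then $a_N+b_N+c_N\to0$.
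\end{itemize}
\end{lemma}

\begin{proof}
The state \eqref{eq:product} is annihilated by $q_x$ and by $\hbar^{1/2}a_k-\alpha_{0,k}$. Together with $\Pi_{x,j}p_xp_y=0$ this gives (i).

In (ii), the choice $f=m_0$ gives $a_N\to0$. We have $\cE_\eps\to\cE(u_0)$, and $h$, $E_\alpha$, $B_\alpha$ converge uniformly with all derivatives. Hence the three linear terms in \eqref{eq:R} tend to zero, and $\limsup\cR\le0$. Now apply Lemma~\ref{lem:coercive}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:coercive} there is a constant $C_1$ such that $\Gamma=\cR+C_1(\beta^a+r_N)$ satisfies
\[
\tfrac12(\beta+r_N)\le\Gamma\le C(\beta+r_N)\qquad\text{on }[0,T].
\]
Lemma~\ref{lem:growth} gives $|d_t\Gamma|\le C\Gamma$. Hence
\begin{align}
\beta(t)\le Ce^{Ct}(\beta(0)+r_N)=Ce^{Ct}\delta_N .
\end{align}
The bounds \eqref{eq:main1}--\eqref{eq:main3} follow from Lemma~\ref{lem:rdm} and $\|E_t-E_{\alpha_t}\|_2+\|B_t-B_{\alpha_t}\|_2\le C\Lambda^{-p}$. The last assertion is Lemma~\ref{lem:initial}(i).\qed

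\medskip
For Remark~\ref{rem:dim} we omit the photon terms and replace $3\eps^{-2}$, $6\eps^{-2}$, $12\eps^{-2}$ by $d\eps^{-2}$, $2d\eps^{-2}$, $4d\eps^{-2}$. Apart from this the dimension enters only in Lemma~\ref{lem:flow}. For $d\ge2$ its proof is unchanged, and the sum \eqref{eq:green} is of the order stated in the remark. For $d=1$ we use instead, with $n=L-1$,
\[
f(\eps)=\frac1n\sum_{l=1}^{n}f(l\eps)-\sum_{l=1}^{n-1}\eps\Big(1-\frac ln\Big)\nabla f(l\eps).
\]
These coefficients avoid the origin, have $\ell^1$ norm at most one and have squared $\ell^2$ norm $O(\eps)$.

\section{Proof of Theorem~\ref{thm:weak}}

The quantum counterpart of $\mathfrak e$ is the operator
\[
\en=1+\eps^{-2}\sum_j\av_x(1-s_x\cdot s_{x+\eps e_j})+\hbar H_f .
\]
For constant $m$ and $\alpha=0$ we have $4\beta^c+\beta^b=\ex\en-1$ and $\cR=\hbar\ex{H_N}+O(1)$. Thus Lemma~\ref{lem:coercive} gives $\frac12\en-C\le\hbar H_N\le C\en$, and $\ex{\Psi_{N,t},\en\Psi_{N,t}}$ is bounded uniformly in $N$ and $t$.

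\subsection{The spin current}

For $x\ne y$ let $\pi_{xy}=\|\frac14(1-\sigma_x\cdot\sigma_y)\Psi\|$ be the norm of the singlet component, and let $\pi_{xx}=0$. In this subsection $y$ need not be a neighbour of $x$.

\begin{lemma}\label{lem:three}
For distinct sites $x,y,z$,
\[
\pi_{xz}\le\pi_{xy}+\pi_{yz},\qquad |\ex{\sigma_x\times\sigma_y+\sigma_y\times\sigma_z-\sigma_x\times\sigma_z}|\le C\pi_{yz}(\pi_{xy}+\pi_{yz}).
\]
\end{lemma}

\begin{proof}
The space $(\C^2)^{\otimes3}$ has no nonzero totally antisymmetric vector. Under permutations of the three spins, the Hilbert space therefore splits into a symmetric part and a multiple of the two-dimensional representation. The three singlet projections vanish on the first part. In the two-dimensional representation they project onto three unit vectors with sum zero. This gives the triangle inequality. It also shows that the component of $\Psi$ in the second part has norm at most $C(\pi_{xy}+\pi_{yz})$.

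The operator $W=\sigma_x\times\sigma_y+\sigma_y\times\sigma_z+\sigma_z\times\sigma_x$ is odd under each transposition. It maps symmetric vectors to totally antisymmetric ones, and hence to zero. So $\|W^a\Psi\|\le C(\pi_{xy}+\pi_{yz})$, and \eqref{eq:odd} for the transposition of $y$ and $z$ completes the proof.
\end{proof}

The triangle inequality implies, for $z\in\T_\eps$ and $0<n\eps<1$,
\begin{align}\label{eq:paths}
\av_x\pi_{x,x+z}\le C|z|\ex\en^{1/2},\qquad (n\eps)^{-2}\av_x\pi_{x,x+n\eps e_j}^2\le\eps^{-2}\av_x\pi_{x,x+\eps e_j}^2 .
\end{align}
Let $\varphi\ge0$ be an even trigonometric polynomial with integral one. Taking a Fej\'er kernel, we can make $\kappa=\int|z|\varphi(z)\,dz$ as small as we like. Put $\tilde s(x)=\av_z\varphi(z-x)s_z$ and $\tilde m=\varphi*m$. If $\eps$ is small, depending on $\varphi$, then for all $v\in\T_\eps\setminus\{0\}$
\begin{align}\label{eq:smooth}
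\av_x\big|\ex{s_x^as_{x+v}^b}-\ex{\tilde s^a(x)\tilde s^b(x+v)}\big|\le C\kappa\ex\en^{1/2}.
\end{align}
Indeed, the second expectation is the average of $\ex{s^a_{x+z}s^b_{x+v+z'}}$ with weight $\varphi(z)\varphi(z')$. The pairs with $z\in\{v,v+z'\}$ have total weight at most $2\|\varphi\|_\infty/N$. For all other pairs, conjugation by two transpositions turns $\sigma_x^a\sigma^b_{x+v}$ into $\sigma^a_{x+z}\sigma^b_{x+v+z'}$. This changes the expectation by at most $4(\pi_{x,x+z}+\pi_{x+v,x+v+z'})$, and \eqref{eq:paths} applies.

We call $Q$ \emph{admissible} if it is a finite real linear combination of products $\ell_\xi\ell_{\xi'}$, where $\xi$ tests only $m$, and $\xi'$ tests only $m$ or only the fields. We obtain $Q(X)$ by replacing $\ell_\xi$ with $X(\xi)$ and symmetrizing.

\begin{lemma}\label{lem:replace}
Let $G,M$ be real matrix-valued trigonometric polynomials, with $G$ antisymmetric. Let $(O_N,O)$ be one of the pairs
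\begin{align}
O_N&=\av_x\,s_x\cdot\big(\eps^{-1}G(x)+M(x)\big)s_{x+\eps e_j},& O(u)&=\int_\T m\cdot(G\partial_j+M)m,\label{eq:pair1}\\
O_N&=\av_x\,s_x\cdot M(x)\hat B(x),& O(u)&=\int_\T m\cdot MB.\label{eq:pair2}
\end{align}
For every $\eta>0$ there is an admissible $Q$ such that $|O-Q|\le\eta\,\mathfrak e$ on $\cX$ and $\pm(O_N-Q(X))\le\eta\,\en$ for large $N$.
\end{lemma}

\begin{proof}
Consider \eqref{eq:pair1}. Fix $\delta\in(0,\frac12)$, let $n=\lfloor\delta/\eps\rfloor$ and put $x_l=x+l\eps e_j$. Summing Lemma~\ref{lem:three} over the triples $(x_0,x_l,x_{l+1})$, $1\le l<n$, gives
\[
\Big|\ex{\sigma_{x_0}\times\sigma_{x_n}}-\sum_{l=0}^{n-1}\ex{\sigma_{x_l}\times\sigma_{x_{l+1}}}\Big|\le C\Big(\sum_{l=0}^{n-1}\pi_{x_lx_{l+1}}\Big)^2 .
\]
The average over $x$ of the right side is at most $C(n\eps)^2\ex\en$. Moreover $\|G(x_l)-G(x)\|\le C\delta$, and $|\ex{\sigma_{x_l}\times\sigma_{x_{l+1}}}|\le C\pi_{x_lx_{l+1}}$ by \eqref{eq:odd}. Since $v\cdot Gv'$ is a linear function of $v\times v'$, we obtain
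\[
\big|\av_x\big\langle\eps^{-1}s_x\cdot G(x)s_{x+\eps e_j}-(n\eps)^{-1}s_x\cdot G(x)s_{x+n\eps e_j}\big\rangle\big|\le C\delta\ex\en .
\]
The large factor $\eps^{-1}$ has now disappeared, and we can apply \eqref{eq:smooth} with $v=n\eps e_j$ and $v=\eps e_j$. For
\[
Q(u)=\int_\T\tilde m(x)\cdot\big(\delta^{-1}G(x)\tilde m(x+\delta e_j)+M(x)\tilde m(x)\big)\,dx
\]
this yields $|\ex{O_N-Q(X)}|\le C(\delta+\kappa/\delta+o(1))\ex\en$ as $N\to\infty$, uniformly in the state. On the classical side, $m\cdot Gm=0$ implies
\[
\delta^{-1}\int_\T m(x)\cdot G(x)m(x+\delta e_j)\,dx=\int_0^1\!\!\int_\T(G^Tm)(x-\theta\delta e_j)\cdot\partial_jm(x)\,dx\,d\theta .
\]
Together with $\|\tilde m-m\|_2\le\kappa\|\nabla m\|_2$ this gives $|O-Q|\le C(\delta+\kappa/\delta)\mathfrak e$. We choose first $\delta$ and then $\kappa$ small.

For \eqref{eq:pair2} we define $Q$ by keeping only the modes $|k|\le\nu$ of $B$. Then $|O-Q|\le C\nu^{-1}\mathfrak e$. The remaining modes of $\hat B$ equal $\sum_j\nabla_j^*Y^j$ with the multipliers $\mathbf 1_{|k|>\nu}d_j/\lambda$. By \eqref{eq:fieldbound} with $\alpha=0$ we have $\|Y^j\|_\Psi^2\le C(\nu^{-2}+\eps)\ex\en$. We sum by parts, use Lemma~\ref{lem:basic}(ii) with constant $m$ when the gradient falls on a spin, and use $\|\sigma^a_x\|=1$ when it falls on $M$. The error is at most $C(\nu^{-1}+\eps^{1/2})\ex\en$.
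\end{proof}

\subsection{Passage to the limit}

For fixed test functions and large $N$, the commutation relations give
\[
\|[X(\xi),X(\xi')]\|\le C\hbar,\qquad \|e^{iX(\xi)}e^{iX(\xi')}-e^{iX(\xi+\xi')}\|\le C\hbar,\qquad X(\xi)^2\le C\en .
\]
For $|\theta|\le1$ the unitary $e^{i\theta X(\xi)}$ rotates each spin by an angle $O(\hbar)$ and shifts finitely many $\hbar^{1/2}a_k$ by $O(\hbar)$. It changes each $\pi_{xy}$ by $O(\hbar)$, and so it increases $\ex\en$ at most by a bounded factor.

Let $\dot X(\xi)=i[H_N,X(\xi)]$. By \eqref{eq:heisenberg} and the identity \eqref{eq:bondsum} with $s$ in place of $w$,
\begin{align}\label{eq:Xdot}
\dot X(\xi)=&-\sum_j\av_x\,s_x\cdot\big(\eps^{-1}G_j+M_j+O(\eps)\big)s_{x+\eps e_j}+g\av_xs_x\cdot F\hat B\nonumber\\
&+(\hat B-gs,\curl f_E)-(\hat E,\curl f_B),
\end{align}
where $G_j=\partial_jF+[F,D_j]$ is antisymmetric and $M_j=\frac12\partial_j^2F-D_j\partial_jF+[F,K_j]$. An integration by parts shows that
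\[
\int_\T m\cdot(G_j\partial_j+M_j)m=\int_\T\big[m\cdot(\partial_jF)\partial_jm+2m\cdot F(D_j\partial_j+K_j)m\big].
\]
Hence the classical expression which corresponds to \eqref{eq:Xdot} through Lemma~\ref{lem:replace} is $V_\xi$. That lemma also shows $\pm\dot X(\xi)\le C\en$. The functions $\chi_N(t,\xi)=\ex{\Psi_{N,t},e^{iX(\xi)}\Psi_{N,t}}$ satisfy
\begin{align}\label{eq:chi}
\partial_t\chi_N(t,\xi)=i\int_0^1\big\langle e^{-i\theta X(\xi)}\Psi_{N,t},\dot X(\xi)\,e^{i(1-\theta)X(\xi)}\Psi_{N,t}\big\rangle\,d\theta .
\end{align}

\emph{Step 1: limit measures.} By the bounds above, the $\chi_N$ are equicontinuous in $(t,\xi)$, for $\xi$ in bounded subsets of any finite-dimensional space of test functions. Along a diagonal subsequence they converge for all $(t,\xi)$. The limit is continuous and positive definite in $\xi$ on each such space. Identify a triple $u$ with the sequence of its real Fourier coefficients. The theorems of Bochner and Kolmogorov give a weakly continuous family of probability measures $\mu_t$ on $\R^{\mathbb N}$ with $\chi_N(t,\xi)\to\int e^{i\ell_\xi}d\mu_t$. Second moments are lower semicontinuous, so $\int\ell_\xi^2\,d\mu_t\le\liminf\|X(\xi)\Psi_{N,t}\|^2$.

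If $Q$ is admissible or linear, then
\begin{align}\label{eq:moments}
\big\langle e^{-i\theta X(\xi)}\Psi_{N,t},Q(X)\,e^{i(1-\theta)X(\xi)}\Psi_{N,t}\big\rangle\to\int Q\,e^{i\ell_\xi}\,d\mu_t .
\end{align}
To see this, replace each factor $X'$ of $Q(X)$ by $(e^{i\vartheta X'}-1)/(i\vartheta)$, and do the same on the right. The modified expressions converge because the $\chi_N$ do. The error on either side is $O(\vartheta)$ uniformly in $N$, since at most one factor is unbounded, it commutes with the other factor, and its second moments are bounded.

\emph{Step 2: the energy.} The bound on second moments, summed over finitely many modes at a time, gives $\frac12\int(\|E\|_2^2+\|B\|_2^2)\,d\mu_t\le\liminf\hbar\ex{H_f}$. The linear constraints on $E$ and $B$ are inherited from $\hat E$ and $\hat B$. From $\|X(f,0,0)\|\le\av_x|f|$ we get $|m|\le1$ for $\mu_t$-almost every $u$.

We now take $n=\lfloor\delta/\eps\rfloor$ in the second inequality of \eqref{eq:paths}. Using \eqref{eq:smooth} and \eqref{eq:moments}, and then letting $\kappa\to0$, we find
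\[
\delta^{-2}\iint_\T\big(1-m(x)\cdot m(x+\delta e_j)\big)\,dx\,d\mu_t\le\liminf\eps^{-2}\av_x\ex{1-s_x\cdot s_{x+\eps e_j}} .
\]
The inner integral equals $\frac12\|m(\cdot+\delta e_j)-m\|_2^2+\int_\T(1-|m|^2)$. Letting $\delta\to0$ and using Fatou's lemma, we conclude that $\mu_t(\cX)=1$ and $\int\mathfrak e\,d\mu_t\le\liminf\ex\en\le C$. The operator $\hbar H_N-\en+1$ is a sum of terms of the types \eqref{eq:pair1} and \eqref{eq:pair2}. Their expectations converge, by Lemma~\ref{lem:replace} and \eqref{eq:moments}. Hence $\int\cE\,d\mu_t\le\liminf\hbar\ex{H_N}$.

\emph{Step 3: the equation.} A bound $\pm Y\le\eta\,\en$ implies $|\ex{\Phi,Y\Phi'}|\le\eta\|\en^{1/2}\Phi\|\,\|\en^{1/2}\Phi'\|$. We may therefore integrate \eqref{eq:chi} in time, apply Lemma~\ref{lem:replace} and \eqref{eq:moments} with dominated convergence, and let $\eta\to0$. The result is
\[
\int e^{i\ell_\xi}\,d\mu_t-\int e^{i\ell_\xi}\,d\mu_0=i\int_0^t\!\!\int V_\xi\,e^{i\ell_\xi}\,d\mu_{t'}\,dt' .
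\]
Here $V_\xi$ is linear in $\xi$ and $|V_\xi|\le C_\xi\mathfrak e$. We set $V_\xi=0$ outside $\cX$. By Fourier inversion and truncation, $\mu_t$ solves the continuity equation on $\R^{\mathbb N}$ for the vector field with components $V_\xi$, tested against smooth functions of finitely many coordinates that are bounded together with their gradients.

The superposition principle \cite[Theorem~7.1]{AT} states the following. Let a weakly continuous family of probability measures on $\R^{\mathbb N}$ solve the continuity equation in this sense on $[0,T]$, for a Borel vector field whose components are integrable with respect to $d\mu_t\,dt$. Then there is a probability measure $\mathbb P$ on $C([0,T];\R^{\mathbb N})$ with time marginals $\mu_t$, concentrated on curves whose components are absolutely continuous and solve the associated differential equation almost everywhere.

By Step 2 and Fubini's theorem, $\mathbb P$-almost every curve lies in $\cX$ for almost all $t$ and satisfies $\int_0^T\mathfrak e(u_t)\,dt<\infty$. It is thus a weak solution, and the theorem follows.\qed

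\end{document}
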